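# Monotone shallow circuits for Majority below the divide-and-conquer bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that Majority has monotone depth-three formulas of size $2^{O(\sqrt{n\log\log\log n})}$. The best previous monotone bound, from 1984, was $2^{O(\sqrt{n\log n})}$. With bottom fan-in $k$, we achieve top fan-in $\mathrm{poly}(n)\,2^{O(n\log\log\log k/k)}$. This answers, in the negative, the question whether monotone circuits require $2^{\Omega(n\log k/k)}$. We also improve the 1984 bound at every larger constant depth. Finally, we show that the maximum number of minimal transversals of an $n$-vertex hypergraph of rank $k$ is $2^{n-\Theta(n/k+\log n)}$.

## 1. Introduction

Let $\mathrm{Th}^n_t(x)=1$ if and only if $x\in\{0,1\}^n$ has at least $t$ ones. Majority is the case $t=\lceil n/2\rceil$.

A $\Sigma_d$ formula has $d$ alternating layers of unbounded fan-in gates, with an OR at the top. A $\Pi_d$ formula has an AND at the top. A formula is *monotone* if it has no negations, and its size is its number of leaves. Let $\mathrm{Size}_3^{+k}(f)$ be the least number of monotone $k$-CNFs whose OR is $f$.

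Logarithms written $\log$ are binary, and
$$L(k)=\log\log\log(k+16).$$

### Previous results

Klawe, Paul, Pippenger and Yannakakis [KPPY] gave monotone depth-$d$ formulas for Majority of size
$$2^{O\left((n(\log n)^{d-2})^{1/(d-1)}\right)}. \tag{1}$$
See also Boppana [Bop]. The construction splits the input into parts and guesses the weight of each part. At depth three it gives $\mathrm{Size}_3^{+k}(\mathrm{Maj})\le \mathrm{poly}(n)\,2^{O(n\log k/k)}$. The known lower bounds are $2^{\Omega(n^{1/(d-1)})}$ at depth $d$ [Bop, Hås], and $2^{\Omega(n/k)}$ at depth three with bottom fan-in $k$ [HJP].

Lecomte and Ramakrishnan [LR] recently removed the logarithms from (1), using negations. Their construction does not apply to monotone circuits.

There was evidence that splitting into parts is optimal in the monotone case. It is optimal for $k=2$ [GKP] and for $k=3$ [GKPRST]. Writing after [LR], Gurumukhani, Kleber, Paturi, Rosin, Saks and Talebanfard [GKPRST, §1] state that the monotone problem remains open. They raise, without formally conjecturing it, the possibility that
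$$\mathrm{Size}_3^{+k}(\mathrm{Maj})\ge 2^{\Omega(n\log k/k)}. \tag{2}$$

A related problem has the same logarithmic gap. Let $M(n,k)$ be the maximum number of inclusion-minimal transversals (hitting sets) of an $n$-vertex hypergraph whose edges have size at most $k$. For large fixed $k$, the best bounds we know of are
$$\binom{2k-1}{k}^{\lfloor n/(2k-1)\rfloor}\le M(n,k)\le \mathrm{poly}(n)\,(2-1/k)^n,$$
from [CCGK] and [FGLS] respectively. The exponential base on the left is $2-\Theta(\log k/k)$.

### New results

**Theorem 1.** For all $1\le k\le n$ and $1\le t\le n$,
$$\mathrm{Size}_3^{+k}(\mathrm{Th}^n_t)\le n^{O(1)}\,2^{O(nL(k)/k)}.$$
In particular, (2) is false. Moreover, $\mathrm{Th}^n_t$ has monotone $\Sigma_3$ formulas of size $2^{O(\sqrt{nL(n)})}$.

**Theorem 2.** For every fixed $d\ge3$, every $\mathrm{Th}^n_t$ has monotone $\Sigma_d$ formulas of size
$$2^{O\left((n(\log\log n)^{d-3}L(n))^{1/(d-1)}\right)}.$$

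**Theorem 3.** Uniformly for $1\le k\le n$,
$$M(n,k)=2^{\,n-\Theta(n/k+\log n)}.$$
In particular, for fixed $k$ the exponential base is $2-\Theta(1/k)$.

Theorem 3 is tight up to the constant in the $\Theta$. Theorems 1 and 2 still differ from the lower bounds by iterated logarithms in the exponent. All constructions are probabilistic.

### Method

We follow the template that Gurumukhani, Kleber, Paturi, Rosin and Talebanfard [GKPRT] used for Inner Product:

1. For each orbit of accepting inputs, construct one consistent CNF that accepts a large fraction of the orbit.
2. Build this CNF as a conjunction of variable-disjoint building blocks.
3. Cover the orbit by symmetric copies of the CNF.

For thresholds the orbits are the Hamming layers, and the covering step also appears in [Ama23, GKP]. Our contribution is a new building block. It has many more than $k$ variables, but its weight can be certified by only $k$ of them.

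Here is the idea. Take $r$ parts, each of size $\Theta(k)$. One clause can afford an exact weight certificate for one part, together with short approximate certificates for the others. Suppose each approximate certificate errs by at most $D$. Consider only inputs whose weight in each part has a prescribed residue modulo $\sigma\ge rD$. If the approximate certificate for some part falls short, then replacing it by the exact one gains at least $\sigma$. This pays for the errors in all $r$ parts.

We therefore guess only a residue for each part, instead of its whole weight. It turns out that $\sigma=(\log\log k)^{O(1)}$ suffices.

The approximate certificates are a form of minimum-based size estimation [FM, Coh]. Handling a rare failure by exposing a whole part was suggested by Pikhurko's Turán systems [Pik]. Residues of part weights also appear, in a different role, in [LR].

## 2. Preliminaries

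The first lemma is the orbit-covering step of [GKPRT], specialized to thresholds.

**Lemma 4.** Suppose a monotone function $\Phi$ on $n$ variables rejects every input of weight less than $t$, and accepts at least a fraction $\gamma>0$ of the inputs of weight $t$. Then $\mathrm{Th}^n_t$ is an OR of $\lceil n/\gamma\rceil$ copies of $\Phi$ with permuted variables.

*Proof.* Choose the permutations independently and uniformly. A fixed input of weight $t$ is missed with probability at most $e^{-n}$, so some choice covers all of them. Heavier inputs are then accepted by monotonicity, and lighter inputs are rejected by every copy. ∎

We identify inputs with sets. For a family $\mathcal G\subseteq 2^V$ and a set $E\subseteq V$, define
$$\ell_{\mathcal G}(E)=\min\{|S|:E\subseteq S\in\mathcal G\},\qquad \min\emptyset=\infty.$$
This is the lower bound on $|S|$ that $E\subseteq S$ certifies, under the promise $S\in\mathcal G$.

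Shrinking $\mathcal G$ can only increase $\ell_{\mathcal G}$. For families $\mathcal G_i$ on disjoint ground sets $V_i$, their *product* is $\mathcal G=\{\bigcup_iS_i:S_i\in\mathcal G_i\}$. For $E_i\subseteq V_i$ it satisfies
$$\ell_{\mathcal G}\Big(\bigcup_iE_i\Big)=\sum_i\ell_{\mathcal G_i}(E_i). \tag{3}$$

A *$W$-dictionary* is a family of at most $4^W$ sets, each of size at most $W$.

**Definition.** A *$(b,W,p)$-block* is a random pair $(\mathcal G,\mathcal C)$ of families on a $b$-element set $V$ with two properties.

* For every $S\subseteq V$, we have $\Pr[S\in\mathcal G]\ge p$.
* In every outcome, $\mathcal C$ is a $W$-dictionary, and every $Y\subseteq V$ contains a set $E\in\mathcal C$ with $\ell_{\mathcal G}(E)\ge|Y|$. We call $E$ a *certificate* for $Y$.

The second property concerns all sets $Y$, including those outside $\mathcal G$.

The *trivial block* $\mathcal G=\mathcal C=2^V$ is a $(b,b,1)$-block. For $V'\subseteq V$, intersecting both families with $2^{V'}$ restricts a $(b,W,p)$-block to a $(|V'|,W,p)$-block.

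The next lemma says when one exact certificate pays for all the approximate ones.

**Lemma 5.** Let $1\le j\le r$. For $1\le i\le j$, let $y_i$ be an integer and let $e_i,f_i\in\mathbb Z\cup\{\infty\}$. Assume that $e_i\ge y_i$, and that
$$f_i<y_i\ \Longrightarrow\ e_i-f_i\ge r(y_i-f_i). \tag{4}$$
Then some index $a$ satisfies $e_a+\sum_{i\ne a}f_i\ge\sum_iy_i$.

*Proof.* If $f_i\ge y_i$ for all $i$, any index works. Otherwise choose $a$ to maximize $y_a-f_a$, and call this maximum $D>0$. By (4), $e_a\ge y_a+(r-1)D$. Every other index has $f_i\ge y_i-D$. Add these inequalities. ∎

## 3. Short approximate certificates

**Lemma 6.** Let $|V|=b$, and let $h\le b$ be an integer with $2b+7\le2^h$. Put
$$\Delta=\frac{2b}{h}\ln(8b+28),\qquad \delta(u)=\frac{2b}{h}\ln(8u\ln b+28).$$
There is a random pair $(\mathcal K,\mathcal D)$ of families on $V$ such that $\Pr[S\in\mathcal K]\ge1/2$ for every $S\subseteq V$. In every outcome, $\mathcal D$ is an $h$-dictionary, and every $Y\subseteq V$ contains a set $F\in\mathcal D$ satisfying:

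* **(a)** $\ell_{\mathcal K}(F)\ge|Y|-\Delta$.
* **(b)** $\ell_{\mathcal K}(F)\ge|Y|-\delta(|S\setminus Y|)$ for every $S\in\mathcal K$ containing $Y$.

We call $F$ the *sketch* of $Y$. Part (b) says that the error is much smaller when $Y$ lies just below a member of $\mathcal K$.

*Proof.* Let $\varepsilon=h/(2b)\le1/2$. Draw independent sets $F_1,F_2,\ldots$, each containing every element of $V$ independently with probability $\varepsilon$. For $Y\subseteq V$, define
$$\pi(Y)=(1-\varepsilon)^{b-|Y|},\qquad J(Y)=\min\{i:F_i\subseteq Y,\ |F_i|\le h\},\qquad Z(Y)=\pi(Y)J(Y).$$

The event $F_i\subseteq Y$ has probability $\pi(Y)$. Conditioned on it, $|F_i|$ has mean at most $h/2$, so $|F_i|\le h$ with probability at least $1/2$. Thus $J(Y)$ is geometric, with success probability between $\pi(Y)/2$ and $\pi(Y)$. For $z\ge0$ it follows that
$$\Pr[Z(Y)<1/4]\le\frac14,\qquad
\Pr[Z(Y)>2z+1]\le\Big(1-\frac{\pi(Y)}2\Big)^{\lfloor(2z+1)/\pi(Y)\rfloor}\le e^{-z}. \tag{5}$$

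*The families.* If some $Y$ has $Z(Y)>2b+7$, put $\mathcal K=\emptyset$ and $\mathcal D=\{\emptyset\}$. Then (a) and (b) hold trivially. By (5), this happens with probability at most $2^be^{-b-3}\le e^{-3}$.

Otherwise let $\mathcal D=\{F_{J(Y)}:Y\subseteq V\}$, and let $\mathcal K$ consist of the sets $S$ such that
$$Z(S)\ge\tfrac14\quad\text{and}\quad Z(Y)\le2|S\setminus Y|\ln b+7\ \text{ for all }Y\subseteq S. \tag{6}$$

For a fixed $S$, (5) shows that the second condition in (6) fails with probability at most
$$\sum_u\binom bu b^{-u}e^{-3}\le e^{-2}.$$
Hence $\Pr[S\notin\mathcal K]\le e^{-3}+1/4+e^{-2}<1/2$.

*The dictionary size.* Since $1-\varepsilon\ge4^{-\varepsilon}$, every $Y$ has
$$J(Y)\le(2b+7)(1-\varepsilon)^{-b}\le(2b+7)2^h\le4^h.$$
So $\mathcal D$ is an $h$-dictionary.

*The error.* Given $Y$, take $F=F_{J(Y)}$. Suppose $F\subseteq S'\in\mathcal K$ and $|S'|\le|Y|$. Then $J(S')\le J(Y)$, so
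$$e^{\varepsilon(|Y|-|S'|)}\le\frac{\pi(Y)}{\pi(S')}=\frac{Z(Y)}{Z(S')}\cdot\frac{J(S')}{J(Y)}\le4Z(Y).$$
Thus $|Y|-|S'|\le\varepsilon^{-1}\ln(4Z(Y))$. The bound $Z(Y)\le2b+7$ gives (a), and the second condition in (6) gives (b). ∎

## 4. The building block

**Lemma 7 (merging).** Suppose we are given a $(b,W,p)$-block. Let $h,\Delta,\delta$ be as in Lemma 6, and let $1\le j\le r\le b$ be integers. Let $\sigma$ be an integer such that one of the following holds:

* **(i)** $\sigma\ge r\Delta$.
* **(ii)** The given block is trivial and $\sigma\ge r\,\delta(r\Delta)$.

Then a $\big(jb,\ W+rh,\ (p/(2\sigma))^j\big)$-block exists.

*Proof.* On a $b$-element set, independently draw $(\mathcal A,\mathcal C)$ from the given block, $(\mathcal K,\mathcal D)$ from Lemma 6, and a uniform residue $c$ modulo $\sigma$. Put
$$\mathcal G=\{S\in\mathcal A\cap\mathcal K:|S|\equiv c\pmod\sigma\}.$$
Every set belongs to $\mathcal G$ with probability at least $p/(2\sigma)$. Every finite value of $\ell_{\mathcal G}$ is congruent to $c$.

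Given $Y$, let $E\in\mathcal C$ be a certificate for it, choosing $E=Y$ in case (ii). Let $F\in\mathcal D$ be its sketch. Write
$$y=|Y|,\qquad e=\ell_{\mathcal G}(E)\ge y,\qquad f=\ell_{\mathcal G}(F)\ge y-\Delta.$$

We claim that $(y,e,f)$ satisfies (4). Suppose $f<y$. Then $f<e$, so the congruence gives
$$e-f\ge\sigma. \tag{7}$$

In case (i), the claim follows from $\sigma\ge r\Delta\ge r(y-f)$.

In case (ii), let $u=e-y$. If $u\ge r\Delta$, including $u=\infty$, then $e-f\ge u\ge r(y-f)$. Suppose instead that $u<r\Delta$. Since $E=Y$, some $S\in\mathcal G\subseteq\mathcal K$ contains $Y$ and has $|S\setminus Y|=u$. Lemma 6(b) gives
$$y-f\le\delta(u)\le\delta(r\Delta)\le\sigma/r,$$
and (7) proves the claim.

Now take $j$ independent copies of this construction on disjoint ground sets. The new family is the product of the $j$ families $\mathcal G$. It contains any fixed set with probability at least $(p/(2\sigma))^j$.

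The new dictionary consists of all unions of a member of $\mathcal C$ from one copy with a member of $\mathcal D$ from each other copy. These unions have size at most $W+rh$. Since $j\le b\le4^h$, their number is at most $j\,4^{W+(j-1)h}\le4^{W+rh}$. By the claim, Lemma 5 and (3), every set contains a certificate of this form. ∎

We apply the lemma twice.

**Proposition 8.** For every sufficiently large $k$, there is an integer $B$ with $\Omega(k\log k)\le B\le k^2$ such that the following holds. For each $1\le v\le B$, there is a $(v,k,p)$-block with
$$\log(1/p)=O\big(vL(k)/k+\log k\big).$$

*Proof.* Set
$$b=\lfloor k/3\rfloor,\qquad r_1=\lceil\log\log b\rceil,\qquad r_2=\lceil\log b\rceil,\qquad B=r_1r_2b.$$
For large $k$, the size conditions of Lemmas 6 and 7 hold in both steps below.

*First merge.* Apply Lemma 7(ii) to the trivial block on $b$ points, with $j=r=r_1$ and $h=\lfloor b/r_1\rfloor$. Here $\Delta=O(r_1\log b)$, so
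$$\delta(r_1\Delta)=O(r_1\log\log b)=O(r_1^2).$$
We may therefore take $\sigma=O(r_1^3)$. This gives an $(r_1b,2b,p_1)$-block with
$$\log(1/p_1)=O(r_1\log r_1)=O(r_1L(k)).$$

*Second merge.* Apply Lemma 7(i) to this block, with $r=r_2$ and $h=\lfloor b/r_2\rfloor$. Its ground set has $r_1b$ points, so $\Delta=O(r_1r_2^2)$. We may take $\sigma=O(r_1r_2^3)$, for which $\log(2\sigma)=O(r_1)$. For each $1\le j\le r_2$ we obtain a $(jr_1b,3b,p)$-block with $\log(1/p)=O(jr_1L(k))$.

Take $j=\lceil v/(r_1b)\rceil$ and restrict to $v$ points. Then $3b\le k$ and
$$jr_1L(k)\le vL(k)/b+r_1L(k)=O\big(vL(k)/k+\log k\big).\qquad∎$$

## 5. Proof of Theorem 1

**Proposition 9.** For all $k\ge1$ and $1\le t\le n$, there is a monotone $k$-CNF with at most $n4^k$ clauses that rejects every input of weight less than $t$, and accepts at least a fraction
$$\gamma=2^{-O(nL(k)/k+\log k)}$$
of the inputs of weight $t$.

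*Proof.* For $k$ below any absolute constant, $x_1\wedge\dots\wedge x_t$ suffices. So assume $k$ is large, and put $m=n-t$.

Partition $[n]$ into $q=\lceil n/B\rceil$ parts $V_1,\ldots,V_q$ of size at most $B$. On each part, independently draw $(\mathcal G_i,\mathcal C_i)$ from the block of Proposition 8. Note that
$$q\log(B+1)=O(n/k+\log k).$$
Consequently, a fixed set $S$ has $S\cap V_i\in\mathcal G_i$ for all $i$ with probability $2^{-O(nL(k)/k+\log k)}$. Fix an outcome in which at least this fraction of the $m$-sets have that property.

There are at most $(B+1)^q$ profiles $(|S\cap V_i|)_i$. Hence there are $m_1,\ldots,m_q$ with sum $m$ such that at least a fraction $\gamma$ of the $m$-sets satisfy
$$S\cap V_i\in\mathcal G_i\quad\text{and}\quad|S\cap V_i|=m_i\qquad\text{for all }i. \tag{8}$$

Define
$$\Phi(x)=\bigwedge_{i=1}^q\ \ \bigwedge_{\substack{E\in\mathcal C_i\\ \ell_{\mathcal G_i}(E)>m_i}}\ \ \bigvee_{v\in E}x_v.$$
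This is a monotone $k$-CNF with at most $n4^k$ clauses. Let $Y$ be the set of zeros of $x$. The clause for $E$ is false exactly when $E\subseteq Y$.

If $x$ has weight less than $t$, then $|Y\cap V_i|>m_i$ for some $i$. A certificate $E$ for $Y\cap V_i$ has $\ell_{\mathcal G_i}(E)>m_i$, so it gives a false clause.

If $Y$ satisfies (8), then every $E\subseteq Y\cap V_i$ has $\ell_{\mathcal G_i}(E)\le m_i$. So no clause is false. ∎

Proposition 9 and Lemma 4 give the first bound of Theorem 1. The resulting formula has size at most
$$\lceil n/\gamma\rceil\cdot n4^k\cdot k=n^{O(1)}\,2^{O(k+nL(k)/k)}. \tag{9}$$
Taking $k=\lceil\sqrt{nL(n)}\rceil$ gives the second bound. ∎

Proposition 9 also bears on the generalized Turán problem of [GKP, GKPRST]. For even $n$, it gives a hypergraph of rank at most $k$ with independence number $n/2$ and with $2^{n-O(nL(k)/k+\log n)}$ maximum independent sets. For large fixed $k$, this is exponentially more than the disjoint-clique construction studied there.

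## 6. Larger depth: proof of Theorem 2

We allow constant leaves, since they can be removed at the end. Put
$$n_d(w)=\frac{w^{d-1}}{(\log\log w)^{d-3}L(w)}.$$
We prove the following by induction on $d$. Implied constants may depend on $d$.

> For all large integers $w$, every threshold function on at most $n_d(w)$ variables has a monotone $\Sigma_d$ formula of size $2^{O(w)}$.

Theorem 2 follows by taking $w=\lceil(n(\log\log n)^{d-3}L(n))^{1/(d-1)}\rceil$. The case $d=3$ is (9) with $k=w$.

Let $d\ge4$, and set $b=\lfloor n_{d-1}(w)\rfloor$ and $r=\lceil\log w\rceil$. Then $w\le b\le w^{d-2}$. By induction, each $\mathrm{Th}^b_y$ has a monotone $\Sigma_{d-1}$ formula $T_y$ of size $2^{O(w)}$. These formulas serve as exact certificates.

The approximate certificates come from standard amplification, as in [Val, OW, Ama09].

**Lemma 10.** There are an integer $g=O(\log^2w)$ and random monotone $\Sigma_{d-1}$ formulas $A_0,\ldots,A_b$ on $b$ variables, each of size $2^{O(w)}$ and top fan-in $2^{O(w/r)}$, with the following property. For each fixed set $S$, with probability at least $1/2$, both of these statements hold:

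* **(a)** For every $y$, the formula $A_y$ accepts all sets of size at least $y$.
* **(b)** $A_y(S)=0$ for every $y\ge|S|+g$.

*Proof.* Let $g=\lceil3\cdot2^{d-1}r\ln b\rceil$, which is at most $w$ for large $w$. For $y<g$, let $A_y=1$.

Fix $y\ge g$. Call a set *heavy* if its size is at least $y$, and *light* if its size is at most $y-g$. A random formula is a *$(p,\eta)$-separator*

* of type 1 if it outputs 1 with probability at least $p$ on each heavy set, and at most $e^{-\eta}p$ on each light set;
* of type 0 if it outputs 0 with probability at least $p$ on each light set, and at most $e^{-\eta}p$ on each heavy set.

*Leaves.* Take a uniformly random variable with probability $1/4$, the constant 0 with probability $1/4$, and the constant 1 otherwise. On input $Y$, this outputs 0 with probability $1/2-|Y|/(4b)$. It is therefore a type-0 separator with $p\in[1/4,1/2]$ and $\eta=g/(2w^{d-2})$. Exchanging the two constants gives a type-1 separator with the same bounds.

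*One layer.* Suppose we have a type-0 separator with $p\le1/2$ and $\eta\le1/2$, and let $s\ge2$. Take the AND of
$$N=\lceil-s/\ln(1-p)\rceil\le s/p+1$$
independent copies. Put $s'=-N\ln(1-p)\in[s,s+1]$.

A heavy set is accepted with probability at least
$$(1-e^{-\eta}p)^N\ge\exp(-s'e^{-\eta})=:p'.$$
A light set is accepted with probability at most $e^{-s'}\le e^{-s\eta/2}p'$. So we obtain a type-1 $(p',s\eta/2)$-separator with $e^{-s-1}\le p'\le1/2$. Dually, an OR turns type 1 into type 0.

*The formula.* Build $d-3$ layers with $s=w$, followed by one layer with $s=w/r$. Choose the leaf type so that the last layer is an AND. Each layer starts from $\eta\le g/(2w)\le1/2$, as required. The result is a type-1 $\Pi_{d-2}$ separator of size $2^{O(w)}$, with
$$p\ge e^{-w/r-1},\qquad \eta=\frac{g}{2^{d-1}r}\ge3\ln b.$$

Let $A_y$ be the OR of $\lceil b/p\rceil=2^{O(w/r)}$ independent copies. It rejects a given heavy set with probability at most $e^{-b}$. It accepts a given light set with probability at most $(b+1)b^{-3}$. Summing over $y$, the probability that (a) or (b) fails is at most
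$$(b+1)\big(2^be^{-b}+(b+1)b^{-3}\big)<1/2.\qquad∎$$

**The inductive step.** Let $n\le n_d(w)$. By adding variables that are later set to zero, we may assume that $rb$ divides $n$ and that $n/b=O(w/\log\log w)$. Split the variables into $q=n/(rb)$ groups, each consisting of $r$ parts of size $b$. Let $\sigma=rg$.

Independently on each part, draw the formulas of Lemma 10 and a uniform residue $c$ modulo $\sigma$. Call a subset $S$ of the part *good* if (a) and (b) hold and $|S|\equiv c\pmod\sigma$. Each subset is good with probability at least $1/(2\sigma)$.

Let $m=n-t$. As in Proposition 9, we can fix the random choices and integers $m_1+\dots+m_q=m$ so that at least a fraction
$$\gamma=(2\sigma)^{-n/b}(rb+1)^{-q}=2^{-O(w)}$$
of the $m$-sets are good in every part and have $m_\alpha$ elements in group $\alpha$, for every $\alpha$. Call these $m$-sets *selected*. Since good sets exist in every part, (a) holds in every part.

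For a formula $\varphi$ on one part, let $\ell(\varphi)$ be the least size of a good set that it accepts, or $\infty$ if there is none. Let $\Psi$ be the OR, over all groups $\alpha$, of all conjunctions $\varphi_1\wedge\dots\wedge\varphi_r$ such that:

* $\varphi_i$ is a formula on the $i$-th part of group $\alpha$;
* one $\varphi_i$ belongs to $\{T_0,\ldots,T_b\}$, and the others belong to $\{A_0,\ldots,A_b\}$;
* $\sum_i\ell(\varphi_i)>m_\alpha$.

By the last condition, $\Psi$ rejects every selected set.

Suppose $|Y|>m$. In some group $\alpha$, the part weights $y_1,\ldots,y_r$ of $Y$ sum to more than $m_\alpha$. Both $T_{y_i}$ and $A_{y_i}$ accept the restriction of $Y$ to part $i$. Put
$$e_i=\ell(T_{y_i})\ge y_i,\qquad f_i=\ell(A_{y_i})>y_i-g,$$
where the second inequality is (b). If $f_i<y_i$, the congruence gives $e_i-f_i\ge\sigma\ge r(y_i-f_i)$. By Lemma 5, $\Psi$ accepts $Y$.

There are at most $qr(b+1)^r=2^{O(\log^2w)}$ conjunctions. Distribute each one over the top OR gates of its factors. This produces at most
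$$2^{O(w)}\big(2^{O(w/r)}\big)^{r-1}=2^{O(w)}$$
terms, each a $\Pi_{d-2}$ formula of size $2^{O(w)}$. So $\Psi$ is a monotone $\Sigma_{d-1}$ formula of size $2^{O(w)}$.

Its dual $\Phi(x)=\neg\Psi(\neg x)$ is a monotone $\Pi_{d-1}$ formula. It rejects all inputs of weight less than $t$ and accepts at least a fraction $\gamma$ of those of weight $t$. Lemma 4 now gives a monotone $\Sigma_d$ formula of size $2^{O(w)}$ for $\mathrm{Th}^n_t$. ∎

## 7. Minimal transversals: proof of Theorem 3

### Upper bound

This direction is known. We include a short form of the argument of [FGLS].

Starting from a set $X$, repeatedly add a uniformly random vertex of the first edge not yet hit. The process ends at any given minimal transversal $T\supseteq X$ with probability at least $k^{-|T\setminus X|}$. Therefore
$$\sum_{T\supseteq X}k^{-|T\setminus X|}\le1.$$
Multiply by $(1-1/k)^{|X|}$ and sum over $X$. By the binomial theorem, each $T$ contributes exactly 1 to the left side. Hence
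$$M(n,k)\le(2-1/k)^n\le2^ne^{-n/(2k)}.$$

Minimal transversals form an antichain, so Sperner's theorem also gives $M(n,k)\le2^n/\sqrt n$. Together these bounds give $M(n,k)\le2^{n-\Omega(n/k+\log n)}$.

### Lower bound

Minimal transversals are the complements of maximal independent sets. Maximality requires certificates only for one-element extensions, so a weaker kind of block suffices.

A *local $(b,W,p)$-block* is a random family $\mathcal G$ on a $b$-element set $V$ with two properties.

* Each subset of $V$ belongs to $\mathcal G$ with probability at least $p$.
* In every outcome, for all $S\in\mathcal G$ and $v\in V\setminus S$, some $E\subseteq S\cup\{v\}$ has $|E|\le W$ and $\ell_{\mathcal G}(E)>|S|$.

The family $2^V$ is a local $(b,b,1)$-block. Local blocks restrict to smaller ground sets as before.

**Lemma 11.** Suppose a local $(b,W,p)$-block exists, and let $h$ be as in Lemma 6. Then a local $(2b,W+h,(p/(2\sigma))^2)$-block exists, where $\sigma=\lfloor\delta(0)\rfloor+1=O(b/h)$.

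*Proof.* Draw $\mathcal A$ from the given block, and form
$$\mathcal G=\{S\in\mathcal A\cap\mathcal K:|S|\equiv c\pmod\sigma\}$$
as in Lemma 7. For $S\in\mathcal G$, apply Lemma 6(b) with $Y=S$. The sketch $F$ of $S$ satisfies $|S|-\sigma<\ell_{\mathcal G}(F)\le|S|$. The congruence forces $\ell_{\mathcal G}(F)=|S|$.

Take the product of two independent copies $\mathcal G_1,\mathcal G_2$. Let $S_1\cup S_2$ be a member, and let $v$ be a point outside it, say in the first ground set. Choose $E\subseteq S_1\cup\{v\}$ with $|E|\le W$ and $\ell_{\mathcal G_1}(E)>|S_1|$. Let $F$ be the sketch of $S_2$. By (3), $E\cup F$ is the required set. ∎

For bounded $k$, the lower bound in Theorem 3 follows from $M(n,k)\ge1$. So let $k$ be large. Let $b$ be the largest power of two not exceeding $k/3$, and let $s=\lceil\log\log b\rceil$.

Start with the local $(b,b,1)$-block and apply Lemma 11 for $i=0,\ldots,s-1$. At step $i$ the ground set has $2^ib$ points, and we use $h=b/2^i$. Since $h\ge b/\log b$, Lemma 6 applies. The modulus is $\sigma_i=O(4^i)$.

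The result is a local $(B,3b,p)$-block, where $B=2^sb=\Theta(k\log k)$ and
$$\log(1/p)=\sum_{i<s}2^{s-i}\log(2\sigma_i)=O(2^s)=O(\log k).$$

Partition $[n]$ into $q=\lceil n/B\rceil$ parts of size at most $B$, and restrict this block to each part $V$. By averaging, there are an outcome $\mathcal G$ and an integer $m$ such that $\mathcal G$ has at least
$$2^{|V|}p/(B+1)=2^{|V|-O(\log k)}$$
members of size $m$.

Take as edges all sets $E\subseteq V$ with $|E|\le k$ and $\ell_{\mathcal G}(E)>m$. A member of $\mathcal G$ of size $m$ contains no edge, while each of its one-element extensions in $V$ contains one. It is therefore a maximal independent set.

The disjoint union of these $q$ hypergraphs has at least
$$2^{n-O(q\log k)}=2^{n-O(n/k+\log k)}$$
maximal independent sets. Since $k\le n$, this proves Theorem 3. ∎

## 8. What remains open

The monotone depth-three complexity of Majority now lies between $2^{\Omega(\sqrt n)}$ and $2^{O(\sqrt{n\log\log\log n})}$. We do not know whether the remaining factor is necessary.

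In our proof it comes from the union bound over the $\binom bu$ ways to delete $u$ elements in (6). That bound makes the first modulus polynomial in $\log\log b$. Theorem 3 needs only the case $u=0$, which is why it has no such loss.
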